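\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}
\title{Additive bases without flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A 1992 conjecture of Jaeger, Linial, Payan and Tarsi predicts that, for
each prime $p$, a bounded number of linear bases of $\bZ_p^n$ always
suffices to obtain every vector as a subset sum. Esperet, de Joannis de
Verclos, Le and Thomass\'e treated vectors with at most two non-zero
entries, by a reduction to a deep theorem on orientations of graphs. We
give a short proof of their theorem that uses only textbook algebra. The
restriction on the entries turns out to play no role: the proof shows
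that any $2p-2$ linear bases suffice, and so gives the whole conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $p$ is a prime, $\bZ_p$ is the field with $p$ elements, and
unions of bases are taken with repetitions. A multiset of vectors of
$\bZ_p^n$ is an \emph{additive basis} if its subset sums cover $\bZ_p^n$.
By the Cauchy--Davenport theorem, $p-1$ non-zero vectors are enough when
$n=1$. Jaeger, Linial, Payan and Tarsi proposed an extension to all
dimensions.

\begin{conj}[\cite{JLPT}]\label{conj}
For each prime $p$ there is an integer $c(p)$ such that, for all $n$,
every union of $c(p)$ linear bases of $\bZ_p^n$ is an additive basis.
\end{conj}

Alon, Linial and Meshulam~\cite{ALM} showed that $O_p(\log n)$ bases
suffice. Call the multiset of non-zero entries of a vector its
\emph{shadow}. The main theorem of Esperet, de Joannis de Verclos, Le and
Thomass\'e reads as follows.

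\begin{thm}[\cite{EJLT}]\label{thm:two}
Let $p\ge3$, $\ell\ge1$ and $t\ge 8\ell(3p-4)+p-2$. Suppose that the
vectors of $t$ linear bases of $\bZ_p^n$ have at most two non-zero
entries each, and have at most $\ell$ distinct shadows of size $2$
altogether. Then the union of these bases is an additive basis.
\end{thm}

The argument in~\cite{EJLT} selects a frequent shadow, takes a random
bipartition of the corresponding graph, finds a highly edge-connected
subgraph with a lemma of Mader, and then rescales and contracts. The main
difficulty lies in the orientation theorem of Lov\'asz, Thomassen, Wu and
Zhang~\cite{LTWZ}, which is applied to this subgraph through a factor
theorem of Thomassen~\cite{Tho}. Jafari~\cite{Jaf} recently found a
shorter route to the orientation theorem, by simultaneous approximation,
matroid partition and rounding. He showed that $p$ bases suffice when all
shadows are $\{1,-1\}$. In another direction, Yu~\cite{Yu} proved
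Conjecture~\ref{conj} for $p=3$, with $c(3)=4$, by a double induction on
two interlocking algebraic statements.

Our proof dispenses with both the reduction and the orientation theorem.
It consists of two short computations and one induction on $n$ with two
cases. Since it never looks at shadows, it yields the following.

\begin{thm}\label{thm:main}
For every prime $p$ and every $n$, the union of any $2p-2$ linear bases
of $\bZ_p^n$ is an additive basis.
\end{thm}

Theorem~\ref{thm:two} follows at once, because
$8\ell(3p-4)+p-2\ge 25p-34\ge 2p-2$. So does Conjecture~\ref{conj}, which
to our knowledge was open for all $p\ge5$.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Several
ideas there are borrowed. The reduction to the non-vanishing of a product
of linear forms, or equivalently of a permanent, is from~\cite{ALM}. The
closest earlier work is~\cite{Yu}: we use the same algebra and, like Yu,
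bound from below the degree of an element annihilated by all these forms.
Lemma~\ref{lem:chains} is a version of known facts on the modular
homology of the Boolean algebra~\cite{BJS,MS}; see
also~\cite[Theorem~5]{Yu}. Our complex is the standard one arising from
Tate's resolution~\cite{Tate}. Studying it through the zeros of an
annihilator is the method of support varieties~\cite{AS,Car}, and Case~1
below is the depth argument familiar from the acyclicity lemma~\cite{PS}.
No result of these papers is assumed. The new ingredient is the weight
bound of Proposition~\ref{prop}, together with its inductive proof.

\smallskip

We remark that Theorem~\ref{thm:two}, as stated, forces a bound that is
linear in $p$ and independent of $\ell$. Let $g$ generate $\bZ_p^*$, and
map $\bZ_p^{n(p-1)}$ onto $\bZ_p^n$ by $e_{i,k}\mapsto g^ke_i$, for
$0\le k\le p-2$. The vectors $e_{i,k+1}-ge_{i,k}$ form a basis of the
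kernel, and a vector with one or two non-zero entries lifts to some
$e_{i,k}$ or $e_{i,k}-ge_{j,m}$. Each basis of such vectors thus lifts
and extends to a basis whose only shadow of size $2$ is $\{1,-g\}$. So
the case $\ell=1$ implies that $25p-34$ bases suffice for every $\ell$.
The rescaling step in~\cite{EJLT} can create new shadows, and we do not
see how to keep $\ell$ fixed there in general. (This is harmless when
$\ell=\binom p2$, the number of all shadows of size $2$.) The question
does not arise in the proof below.

\section{Consequences for flows and orientations}

Let $\vec G=(V,\vec E)$ be a directed graph. The \emph{boundary} of a map
$f:\vec E\to\bZ_p$ assigns to each vertex the total value leaving it
minus the total value entering it. The next statement appears
in~\cite{EJLT} with edge-connectivity $(6p-8)(p-1)$.

\begin{cor}\label{cor}
Suppose that the underlying graph of $\vec G$ is $(4p-4)$-edge-connected,
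and that each arc $e$ has a list $\{a_e,b_e\}$ of two distinct elements
of $\bZ_p$. Then every $\beta\in\bZ_p^V$ with sum zero is the boundary of
a map $f$ with $f(e)\in\{a_e,b_e\}$ for all $e$.
\end{cor}

\begin{proof}
A $2k$-edge-connected graph has $k$ edge-disjoint spanning
trees~\cite{NW,Tut}; take $k=2p-2$. To an arc $e=(u,v)$ attach the vector
$(b_e-a_e)(\mathbf 1_u-\mathbf 1_v)$. Each tree gives a linear basis of
the zero-sum subspace of $\bZ_p^V$. By Theorem~\ref{thm:main}, the
vectors of some set of arcs sum to $\beta$ minus the boundary of
$e\mapsto a_e$. Choose $b_e$ on these arcs and $a_e$ on the others.
\end{proof}

For odd $p$, lists of the form $\{c_e,-c_e\}$ give the theorem
of~\cite{EJLT} on weighted orientations, again with edge-connectivity
$4p-4$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $K$ be the algebraic closure of $\bZ_p$. Besides the long exact
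cohomology sequence and the K\"unneth formula
$H(X\otimes_KY)=H(X)\otimes_KH(Y)$, we need two standard facts
(see~\cite{AM}).
\begin{itemize}
\item \emph{Hilbert's Nullstellensatz.} An ideal of $K[x_1,\dots,x_n]$
with no zero in $K^n\setminus\{0\}$ contains a power of each $x_i$.
\item \emph{Krull's intersection theorem.} If $I$ is an ideal of a
Noetherian ring and $M$ is a finitely generated module, then each element
of $\bigcap_k I^kM$ is annihilated by an element of $1+I$.
\end{itemize}

For a finite set $S$, let $A_S$ be the commutative algebra
$K[y_e:e\in S]/(y_e^2:e\in S)$. In characteristic $p$, every linear form
$u\in A_S$ satisfies $u^p=0$. Given vectors $(v_e)_{e\in E}$ in $K^n$,
seen as the columns of a matrix, we record the rows as the linear forms
\[
u_i=\sum_{e\in E}v_e(i)\,y_e\in A_E\qquad(1\le i\le n).
\]
Our goal is to show that $(u_1\cdots u_n)^{p-1}\ne0$ when the vectors
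form $2p-2$ bases.

We begin with a single form $u$. A \emph{chain} of length $r$ is a
sequence $g,ug,\dots,u^{r-1}g$ of non-zero homogeneous elements with
$u^rg=0$. Necessarily $r\le p$.

\begin{lem}\label{lem:chains}
Let $u\in A_S$ be a linear form in which every variable has a non-zero
coefficient. Then $A_S$ has a basis made of chains $g,\dots,u^{r-1}g$,
each satisfying $r=p$ or $2\deg g+r-1=|S|$.
\end{lem}

\begin{proof}
Rescale the variables so that $u$ is their sum. For $S=\emptyset$, take
the chain consisting of $1$. Now add a variable $y$. For each old chain,
with span $L$, we split $L\oplus yL$ into chains for $u+y$. If $r=p$,
take the chains starting at $g$ and at $yg$, both of length $p$. If
$r<p$, put $h=ug+(1-r)yg$. For $j\ge1$ we have
\begin{align*}
(u+y)^jg&=u^jg+j\,yu^{j-1}g,\\
(u+y)^{j-1}h&=u^jg+(j-r)\,yu^{j-1}g.
\end{align*}
Since $r\ne0$ in $K$, the chains starting at $g$ and $h$ have lengths
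$r+1$ and $r-1$ (the second is absent if $r=1$), and together they form a
basis of $L\oplus yL$. Both satisfy the required equation with $|S|+1$ in
place of $|S|$.
\end{proof}

To handle all the rows together, put $P=K[x_1,\dots,x_n]$, let $\Lambda$
be the exterior algebra on $\theta_1,\dots,\theta_n$, and set
\[
C=A_E\otimes P\otimes\Lambda,\qquad
D=\sum_{i=1}^n\bigl(u_i\theta_i+x_iu_i^{p-1}\partial_i\bigr).
\]
Here $\theta_i$ acts by left multiplication, and $\partial_i$ is the
contraction: $\partial_i(\omega+\theta_i\omega')=\omega'$ when
$\omega,\omega'$ do not involve $\theta_i$. These $2n$ operators square
to zero and anticommute, except that
$\theta_i\partial_i+\partial_i\theta_i=1$. Hence
$D^2=\sum_ix_iu_i^p=0$. We grade $C$ in two ways, and $D$ is homogeneous
for both:
\[
\begin{array}{l|ccc|c}
 & y_e & \theta_i & x_i & D\\ \hline
\text{weight} & 2 & p-2 & 0 & +p\\
\text{level} & 0 & 1 & 2 & +1
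\end{array}
\]
The part $C_w$ of weight $w$ is a finitely generated $P$-module. We write
$H_w(C)$ for the part of weight $w$ of $\ker D/\operatorname{im}D$.

Row operations affect this complex only by a change of variables.

\begin{lem}\label{lem:row}
Let $j\ne1$ and $\lambda\in K$, and define $D'$ like $D$, with
$u_1+\lambda u_j$ in place of $u_1$. There is a weight-preserving
isomorphism of complexes $\tau:(C,D')\to(C,D)$ such that, for all
$f\in P$ and $z\in C$,
\[
\tau(fz)=f(x_1,\dots,x_j-\lambda^px_1,\dots,x_n)\,\tau(z).
\]
\end{lem}

\begin{proof}
Put $u=u_1+\lambda u_j$, and let $q$ be the value at $(u_1,u_j)$ of the
polynomial $((X+\lambda Y)^{p-1}-X^{p-1})/Y$. Since
$(X+\lambda Y)^p=X^p+\lambda^pY^p$, we have
\[
u^{p-1}-u_1^{p-1}=qu_j,\qquad
\lambda u^{p-1}-\lambda^pu_j^{p-1}=-qu_1.
\]
Let $\sigma$ be the algebra automorphism of $C$ with
$\theta_j\mapsto\theta_j-\lambda\theta_1$ and
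$x_j\mapsto x_j-\lambda^px_1$ that fixes the other generators.
Conjugation by $\sigma$ sends $\partial_1$ to
$\partial_1+\lambda\partial_j$ and fixes the other $\partial_i$. The two
identities above therefore give
\[
\sigma D'\sigma^{-1}=D+Q,\qquad\text{where }
Q=x_1q\,(u_j\partial_1-u_1\partial_j).
\]
The operator $N=x_1q\,\partial_1\partial_j$ is $P$-linear and preserves
weight. It satisfies $ND-DN=Q$ and $N^2=QN=0$, so
$D+Q=(1+N)D(1-N)$. Take $\tau=(1-N)\sigma$.
\end{proof}

\begin{prop}\label{prop}
If $(v_e)_{e\in E}$ can be partitioned into at most $2p-2$ linearly
independent families in $K^n$, then $H_w(C)=0$ for all $w<|E|$.
\end{prop}

\begin{proof}
We use induction on $n$. If $n=0$ then $E$ is empty, and $C$ has no
negative weights. Let $n\ge1$, suppose that $w<|E|$ is the least weight
with $H_w(C)\ne0$, and take a cycle $z\in C_w$ that is not a boundary.
Let $J\subseteq P$ be the annihilator of its class.

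\medskip\noindent
\emph{Case 1: $J$ has no zero in $K^n\setminus\{0\}$.}
By the Nullstellensatz, some non-zero multiple of the class of $z$ is
annihilated by all of $x_1,\dots,x_n$. Put
$C^{(i)}=C/(x_1,\dots,x_i)C$. Multiplication by $x_i$ is injective on
$C^{(i-1)}$, with cokernel $C^{(i)}$. So there are exact sequences
\[
H_k(C^{(i-1)})\to H_k(C^{(i)})\xrightarrow{\ \delta\ }
H_{k+p}(C^{(i-1)})\xrightarrow{\ x_i\ }H_{k+p}(C^{(i-1)}).
\]
The map $\delta$ applies $D$ to a lift and divides by $x_i$; it is
$P$-linear and lowers the level by $1$. By induction on $i$, these
sequences show that $H_k(C^{(i)})=0$ for $k<w-ip$, and that the composite
of the maps $\delta$ is an isomorphism
\[
H_{w-ip}(C^{(i)})\cong\{h\in H_w(C): x_1h=\dots=x_ih=0\}.
\]
For $i=n$ the right side is non-zero, and the isomorphism lowers the
level by $n$. Hence $C^{(n)}=A_E\otimes\Lambda$ contains a monomial of
weight $w-np$ and level at least $n$. Such a monomial is divisible by
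$\theta_1\cdots\theta_n$, so $w-np\ge n(p-2)$. This gives
$w\ge(2p-2)n\ge|E|$, a contradiction.

\medskip\noindent
\emph{Case 2: $J$ has a zero $a\ne0$.}
Permute the rows so that $a_1\ne0$, and apply Lemma~\ref{lem:row} with
$\lambda^p=a_j/a_1$ for each $j\ge2$. Row operations preserve linear
independence, so we may assume that $a=(a_1,0,\dots,0)$.

Let $S=\{e:v_e(1)\ne0\}$ and $F=E\setminus S$. The vectors indexed by $F$
lie in $K^{n-1}$, with coordinates $2,\dots,n$. Denote their rows by
$\bar u_2,\dots,\bar u_n\in A_F$ and their complex by $\bar C$. On
$\tilde C=C[x_1^{-1}]$, consider the simpler differential
\[
D_0=\bigl(u_1\theta_1+x_1u_1^{p-1}\partial_1\bigr)
+\sum_{i\ge2}\bigl(\bar u_i\theta_i+x_i\bar u_i^{p-1}\partial_i\bigr).
\]
Then $(\tilde C,D_0)$ is the tensor product of complexes
$T\otimes_K\bar C$, where
$T=A_S[x_1^{\pm1}]\oplus A_S[x_1^{\pm1}]\theta_1$ has the first bracket
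as its differential.

The complex $T$ splits along the chains given by Lemma~\ref{lem:chains}
for $u_1$. A chain of length $p$ contributes no cohomology. For a chain
of length $r<p$ starting at $g$, the cohomology is spanned over
$K[x_1^{\pm1}]$ by $u_1^{r-1}g$ and $g\theta_1$, which have weights
$|S|+r-1$ and $|S|+p-1-r$. So $T$ is exact in weights below $|S|$. By
induction, $\bar C$ is exact in weights below $|F|$. As $w<|S|+|F|$, the
K\"unneth formula shows that $(\tilde C,D_0)$ is exact in weight $w$.

To pass from $D_0$ to $D$, give \emph{height} $1$ to $\theta_i$ and $p$
to $x_i$ for $i\ge2$, height $-1$ to $y_e$ for $e\in F$, and height $0$
to the other generators. Then $D_0$ preserves height. Every term of
$D-D_0$ increases it, because $u_i-\bar u_i$ involves only variables
indexed by $S$. Consequently the component of least height of a non-zero
$D$-cycle in $\tilde C_w$ is a $D_0$-cycle. It thus equals $D_0b$ for
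some $b\in\tilde C_{w-p}$ of the same height, and subtracting $Db$ from
the cycle leaves only terms of greater height.

Repeating this step, we can change $z$ by a boundary so that all its
terms have height at least $pk+n$, for any given $k$. Such terms lie in
$I^k\tilde C_w$, where $I$ is the ideal $(x_2,\dots,x_n)$ of
$P[x_1^{-1}]$. By Krull's theorem, applied to
$\tilde C_w/D\tilde C_{w-p}$, we have $fz\in D\tilde C$ for some
$f\in1+I$. Clearing denominators gives $x_1^sf\in J$ for large $s$. But
this polynomial takes the value $a_1^s\ne0$ at $a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(v_e)_{e\in E}$ be the union of the bases, so that $|E|=(2p-2)n$.
Among the non-zero products $z=u_1^{k_1}\cdots u_n^{k_n}$ in $A_E$,
choose one of largest degree. All $k_i$ are at most $p-1$, and $u_iz=0$
for every $i$, so $Dz=0$. Since $z$ has level $0$, it is not a boundary.
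By Proposition~\ref{prop}, its weight $2(k_1+\dots+k_n)$ is at least
$(2p-2)n$. Hence every $k_i$ equals $p-1$, that is,
$(u_1\cdots u_n)^{p-1}\ne0$ in $A_E$.

Given $\beta\in\bZ_p^n$, it follows that the polynomial
\[
\Phi(Y)=\prod_{i=1}^n\Bigl(1-\Bigl(\sum_{e\in E}v_e(i)Y_e-\beta_i
\Bigr)^{p-1}\Bigr)
\]
contains a square-free monomial of top degree $(p-1)n$. Replacing every
power $Y_e^k$ with $k\ge2$ by $Y_e$ changes neither the coefficient of
this monomial nor the values of $\Phi$ on $\{0,1\}^E$. A non-zero
multilinear polynomial cannot vanish on all of $\{0,1\}^E$, so
$\Phi(\varepsilon)\ne0$ for some $\varepsilon\in\{0,1\}^E$. By Fermat's
little theorem, $\sum_e\varepsilon_ev_e=\beta$.
\end{proof}

\end{document}
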